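\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\ri}{\mathrm i}
\newcommand{\MP}{\mathrm{MP}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

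\title{Page's Law for the Eigenstates of Sums of Random Tensor Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H=\sum_{i=1}^k(U_i\otimes V_i+U_i^*\otimes V_i^*)$ act on $\bC^N\otimes\bC^M$, where the $U_i,V_i$ are independent Haar unitaries, $M\le N$ grow proportionally, and $k$ is a sufficiently large constant. We show that every bulk eigenvector of $H$ has Marchenko--Pastur entanglement spectrum and entanglement entropy $\log M-M/(2N)+o(1)$. This proves the random state prediction for eigenstate entanglement, including Page's constant, in a model whose two halves interact through a bounded number of terms. As a consequence, each bulk eigenvector can be coupled to a uniformly random state at distance $o(1)$.
\end{abstract}

\section{Introduction}
The eigenstates of a chaotic many-body Hamiltonian are expected to behave like random vectors. This is the many-body form of Berry's conjecture, and its most studied consequence is that eigenstates are as entangled as random states \cite{Deutsch,VR,LG,MS}. There is extensive numerical evidence, surveyed in \cite{BHKRV}, but little has been proved for interacting systems.

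We measure entanglement through the Schmidt coefficients. Throughout, $M=M(N)\le N$ and $M/N\to\gamma\in(0,1]$.

\begin{dfn}
View a unit vector $\Psi\in\bC^N\otimes\bC^M$ as an $N\times M$ matrix, and let $p_1\ge\dots\ge p_M$ be its squared singular values. Its \emph{entanglement spectrum} and \emph{entanglement entropy} are
\[
\mu_\Psi=\frac1M\sum_{j}\delta_{Mp_j},\qquad \cS(\Psi)=-\sum_jp_j\log p_j .
\]
\end{dfn}

Let $\MP_\gamma$ be the Marchenko--Pastur law of mean $1$ and variance $\gamma$. A uniformly random unit vector satisfies \emph{Page's law} \cite{Page,FK}:
\begin{equation}\label{eq:page}
\mu_\Psi\to\MP_\gamma\ \text{ weakly},\qquad \log M-\cS(\Psi)\to\int x\log x\,d\MP_\gamma(x)=\frac\gamma2 .
\end{equation}

The eigenvectors of a GUE matrix satisfy \eqref{eq:page} by symmetry. Such a matrix, however, needs $M^2$ terms when written as a sum of products $A\otimes B$, whereas a finite range spin chain cut in two needs only a bounded number. The question we answer is whether a generic interaction with a bounded number of terms already produces \eqref{eq:page}. We work with the following model.

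\begin{dfn}
Fix $k\ge2$, and set $d=2k$ and $q=d-1$. Let $U_1,\dots,U_k\in\mathrm U(N)$ and $V_1,\dots,V_k\in\mathrm U(M)$ be independent and Haar distributed, and put
\[
H=\sum_{i=1}^k\big(U_i\otimes V_i+U_i^*\otimes V_i^*\big).
\]
\end{dfn}

The eigenvalue distribution of $H$ converges to the Kesten--McKay law on $[-2\sqrt q,2\sqrt q]$. We call the interior of this interval the \emph{bulk}. The number of random parameters in $H$ is only proportional to its dimension, as it is for a random regular graph.

\begin{thm}\label{thm:main}
There is $k_0=k_0(\gamma)$ such that, for every $k\ge k_0$ and every compact subset $I$ of the bulk, the following holds almost surely. Page's law \eqref{eq:page} holds uniformly over all unit eigenvectors of $H$ with eigenvalue in $I$. More generally, it holds uniformly over all unit vectors $\Psi$ such that $\|(H-E)\Psi\|_2\le(\log N)^{-300}$ for some $E\in I$.
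\end{thm}

Because the model is invariant under changes of basis in each factor, the theorem determines the law of the whole eigenvector.

\begin{cor}\label{cor:haar}
Let $k\ge k_0$, and let $j/(NM)$ stay bounded away from $0$ and $1$. Let $\Psi$ be a uniformly random unit vector in the eigenspace of the $j$th eigenvalue of $H$. Then $\Psi$ can be coupled to a uniformly random unit vector $\Psi'\in\bC^N\otimes\bC^M$ so that $\|\Psi-\Psi'\|_2\to0$ in probability.
\end{cor}

We know of no earlier proof of \eqref{eq:page}, even for most eigenstates, for a Hamiltonian with a bounded number of product terms. Rigorous results on interacting systems include near maximal entanglement of small subsystems of spin chains \cite{KLW}, upper bounds on the average entropy \cite{Huang}, and lower bounds on a R\'enyi entropy in the SYK model \cite{NW}. Tensor products of independent random matrices have been studied intensively because of their role in the Peterson--Thom conjecture \cite{Hayes,BeC,BC2,MdlS,CGV}. Those works determine the limiting spectrum and do not treat eigenvectors.

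Theorem \ref{thm:main} does not cover the spectral edges, and for $2\le k<k_0$ we prove only the weaker Theorem \ref{thm:gauss} below. It also makes no claim about geometrically local Hamiltonians, where corrections of order one to Page's constant are expected \cite{Huang,HMK}.

\subsection{The two key estimates}
The first step identifies the shape of the entanglement spectrum. Write $\MP_{\gamma,\sigma^2}$ for the image of $\MP_\gamma$ under $x\mapsto\sigma^2x$.

\begin{thm}\label{thm:gauss}
For every $k\ge2$, the following holds almost surely. If $E$ is in the bulk and $\Psi_N$ are unit vectors, defined along a subsequence, with $\|(H-E)\Psi_N\|_2\to0$, then every weak limit point of $\mu_{\Psi_N}$ equals $\MP_{\gamma,\sigma^2}$ for some $\sigma\in[0,1]$.
\end{thm}

This is a noncommutative counterpart of the theorem of Backhausz and Szegedy \cite{BS} that almost eigenvectors of random regular graphs are Gaussian with variance at most one. As on graphs, mass can be lost. If $f$ is a fixed polynomial concentrated near $E$, then $f(H)$ maps a product state to an approximate eigenvector of bounded rank, and letting the degree grow slowly gives $\sigma=0$. For true eigenvectors of random regular graphs, variance one is obtained in \cite{HHY,HHW} using local laws. Our second step needs no local law.

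\begin{thm}\label{thm:deloc}
There is $k_0=k_0(\gamma)$ such that, for $k\ge k_0$ and $I$ a compact subset of the bulk, there is a constant $C$ with the following property. Almost surely, for all large $N$, all $E\in I$ and all unit vectors $\Psi$,
\[
p_j\le\frac Cj\Big(\frac jN+\|(H-E)\Psi\|_2\Big)^{1/100},\qquad 1\le j\le M.
\]
\end{thm}

Two devices in the proof of Theorem \ref{thm:gauss} are taken from work on graphs. We combine a first moment entropy inequality with the addition of an independent Gaussian wave, as in \cite{BS}. We realize that wave as white noise passed through the resolvent, as Dembo and McKenzie do \cite{DM}. The inequality used in those papers compares stars with edges and comes from counting graphs. Ours comes from moving one unitary along a flow that depends on the noisy eigenvector. It gives an approximate Schwinger--Dyson equation on the unitary group (compare \cite{CGM}), with an error controlled by the \emph{size} of the vector field. We then find vector fields whose size tends to zero while their divergence does not.

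Theorem \ref{thm:deloc} uses a net of low rank states and concentration of measure, a scheme familiar from \cite{HLW}, together with a test vector built from the Green's function. Test vectors were used to prove delocalization in a different setting in \cite{RV}. We estimate ours by the polynomial method of \cite{CGTV,MdlS,CGV}.

\section{Preliminaries}
\subsection{Notation and conventions}
Let $\bF$ be the free group on $k$ generators, with identity $e$ and word length $|x|$. Let $S$ be the set of the $d$ generators and their inverses. The unitaries define representations $x\mapsto U_x$ and $x\mapsto V_x$ of $\bF$. After replacing each $V_i$ by its complex conjugate, $H$ acts on the space of $N\times M$ matrices, of dimension $n=NM$, by
\[
H=\sum_{s\in S}\pi(s),\qquad \pi(x)X=U_xXV_x^* .
\]
We write $\pi(g)=\sum_xg(x)\pi(x)$, and similarly for the left regular representation $\lambda$. For $f$ continuous on $[-d,d]$, put $\hat f=f(\lambda(\mathbf 1_S))\delta_e\in\ell^2(\bF)$. Then $\|\hat f\|_{\ell^2}\le\|f\|_\infty$, and $f(H)=\pi(\hat f)$ if $f$ is a polynomial. The Green's function $G_z$ is $\hat f$ for $f(x)=(x-z)^{-1}$.

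The operator norm is $\|\cdot\|$, the Schatten norms are $\|\cdot\|_p$, and $\tr$ is the normalized trace of a square matrix. For matrices of any shape we also use
\[
\langle X,X'\rangle=M^{-1}\Tr X^*X',\qquad |X|=\langle X,X\rangle^{1/2}.
\]
The results we quote on Haar unitaries are stated in Appendix \ref{app:free}. Those on $G_z$ and the spherical function $\varphi_E$ are in Appendix \ref{app:green}.

\subsection{Proof of Theorem \ref{thm:main}}
We first deduce the main results from the two key estimates.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\theta=(\log N)^{-300}$, and take any $E_N\in I$ and unit vectors $\Psi_N$ with $\|(H-E_N)\Psi_N\|_2\le\theta$. Every subsequence has a further subsequence along which $E_N$ and $\mu_{\Psi_N}$ converge. By Theorem \ref{thm:gauss}, the limit measure is some $\MP_{\gamma,\sigma^2}$. By Theorem \ref{thm:deloc}, for fixed $\epsilon>0$,
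\[
\sum_{j\le\theta N}p_j(1+\log M)\le C\theta^{1/100}\log^2N\to0,\qquad
\sum_{\theta N<j\le\epsilon N}p_j\big(1+\log_+(Mp_j)\big)\le C\epsilon^{1/200}.
\]
Also $Mp_j\le1/\epsilon$ for $j>\epsilon N$. So $x$ and $x\log x$ are uniformly integrable with respect to $\mu_{\Psi_N}$. The first fact gives $\sigma=1$. The second gives the entropy, since $\log M-\cS(\Psi)=\int x\log x\,d\mu_\Psi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:haar}]
By \eqref{eq:dos}, the $j$th eigenvalue eventually lies in a fixed compact subset of the bulk. The laws of $\Psi$ and $\Psi'$ are invariant under left and right multiplication by unitaries, so we may couple them to have the same singular vectors. Then $\|\Psi-\Psi'\|_2$ is the quadratic Wasserstein distance between the images of $\mu_\Psi$ and $\mu_{\Psi'}$ under $x\mapsto\sqrt x$. These images have a common weak limit, and their second moments equal that of the limit. Hence the distance tends to zero.
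\end{proof}

\subsection{Proof of Theorem \ref{thm:gauss}}\label{sec:setup}
Fix the unitaries, and take $E$ and $\Psi=\Psi_N$ as in Theorem \ref{thm:gauss}, along a subsequence on which $\mu_\Psi$ converges. Write $G=G_{E+\ri0}$ and $\varphi=\varphi_E$. For each $\eta\in\{1,\frac12,\frac13,\dots\}$, choose $z$ with $\Im z=\eta$ and with $\Re z$ rational and within $\eta$ of $E$. Let $\xi$ be an $N\times M$ matrix of independent centered complex Gaussians of variance $1/N$. For rational $\tau\in(0,1)$, put
\begin{equation}\label{eq:Y}
Y=\sqrt M\,\Psi+\tau\sqrt\eta\,(H-z)^{-1}\xi .
\end{equation}

The phrase \emph{in the limit} means that first $N\to\infty$ and then $\eta\to0$, each along a fixed nonprincipal ultrafilter. We keep the same symbols for traces and inner products and for their limits. By \eqref{eq:dos}, \eqref{eq:resid} and Gaussian concentration, for almost every $\xi$ we have in the limit
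\begin{equation}\label{eq:Yfacts}
|Y-\sqrt M\Psi|^2=\tau^2\Im G(e)\le4\tau^2,\qquad |(H-E)Y|=0 .
\end{equation}
Let $\nu$ be the limit of the eigenvalue distribution of $Y^*Y$, and let $\sigma_\tau^2=\int x\,d\nu<\infty$. For rational $\zeta>0$, define
\[
P=(1+\zeta YY^*)^{-1},\quad Q=(1+\zeta Y^*Y)^{-1},\quad \alpha(x)=\tr(U_xP),\quad\beta(x)=\tr(QV_x^*).
\]
The next proposition says that $Y$ obeys the integration by parts formula of a Gaussian wave.

\begin{prop}\label{prop:stein}
For almost every choice of the unitaries, the following holds for all $E,\Psi,\tau,\zeta$ as above and almost every $\xi$. For $u,u'\in\bF$, the matrix $F=U_uPYV_{u'}^*$ satisfies, in the limit,
\[
\langle Y,F\rangle=\sigma_\tau^2\sum_{x\in\bF}\varphi(x)\,\alpha(xu)\,\beta(xu').
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
We have $\zeta PYY^*=1-P$ and $\zeta Y^*PY=1-Q$. Taking one of the two group elements in Proposition \ref{prop:stein} to be $e$ gives
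\begin{align*}
\alpha(u)&=\mathbf 1_{u=e}-\gamma\zeta\sigma_\tau^2\sum_x\varphi(x)\beta(x)\alpha(xu),&
\beta(u)&=\mathbf 1_{u=e}-\zeta\sigma_\tau^2\sum_x\varphi(x)\alpha(x)\beta(xu).
\end{align*}
By \eqref{eq:bessel}, $\alpha$ and $\beta$ have $\ell^2$ norm at most $1$. Let $\alpha^\circ,\beta^\circ$ be their restrictions to $\bF\setminus\{e\}$. By \eqref{eq:haagerup} and \eqref{eq:phi}, convolution by $\varphi\beta^\circ$ has norm at most $\sum_r(r+1)^2q^{-r/2}\|\beta^\circ\|_{\ell^2}$, and likewise for $\varphi\alpha^\circ$. Separating the terms $x=e$, we obtain
\[
\|\alpha^\circ\|_{\ell^2}+\|\beta^\circ\|_{\ell^2}\le C\zeta\sigma_\tau^2\big(\|\alpha^\circ\|_{\ell^2}+\|\beta^\circ\|_{\ell^2}\big).
\]
So $\alpha^\circ=\beta^\circ=0$ for small $\zeta$. Since $\alpha(e)=1-\gamma+\gamma\beta(e)$, the number $\beta(e)=\int(1+\zeta x)^{-1}d\nu$ is the positive solution of
\[
1-\beta(e)=\zeta\sigma_\tau^2\,\beta(e)\big(1-\gamma+\gamma\beta(e)\big).
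\]
This is the Marchenko--Pastur equation. It holds for all small rational $\zeta$, so $\nu=\MP_{\gamma,\sigma_\tau^2}$.

By \eqref{eq:Yfacts} and the Hoffman--Wielandt inequality for singular values, $\nu$ tends weakly to $\lim\mu_\Psi$ as $\tau\to0$. Hence $\lim\mu_\Psi=\MP_{\gamma,\sigma^2}$ for some $\sigma$, and $\sigma\le1$ by Fatou's lemma.
\end{proof}

Proposition \ref{prop:stein} is proved in Sections \ref{sec:entropy} and \ref{sec:field}. Theorem \ref{thm:deloc} is proved in Section \ref{sec:deloc}, which can be read independently.

\section{An entropy inequality for almost eigenvectors}\label{sec:entropy}
We keep the notation of Section \ref{sec:setup}. The derivative of $F$ with respect to $Y$ in the direction $X$ is
\begin{equation}\label{eq:DF}
aXb+a'X^*b',\qquad a=U_uP,\quad b=QV_{u'}^*,\quad a'=-\zeta U_uPY,\quad b'=PYV_{u'}^* .
\end{equation}
Fix $s\in S$, a rational $\omega\in(0,1)$, and a finitely supported $g:\bF\to\mathbb Q+\ri\mathbb Q$. Define
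\begin{gather*}
Y_s=\pi(s)Y,\qquad \chi=\big(1+\omega(YY^*+Y_sY_s^*)\big)^{-1},\qquad T=\chi Y_s,\\
w=\pi(g)F,\qquad A=\chi wT^*-Tw^*\chi .
\end{gather*}
The anti-Hermitian matrix $A$ is our vector field. The cutoff $\chi$ is needed because we have no bound on $\|Y\|$.

The inequality compares two linear functionals of $g$. The first is
\[
\cD(g)=\sum_{y,x}\epsilon(y,x)\,g(yx)\,\tr(\chi U_y)\,\big\langle T,(\pi(x)F)V_y^*\big\rangle .
\]
The sum is over pairs with $|yx|=|y|+|x|$. The sign $\epsilon(y,x)$ is $1$ if $x$ begins with $s$, is $-1$ if $y$ ends with $s^{-1}$, and is $0$ otherwise. The second functional is defined in the limit by
\begin{gather*}
\cL(g)=\cM_g(\chi,T^*Y_s,e)-\cM_g(\chi,T^*Y,s),\\
\cM_g(K,Z,h)=\sum_{x,y}G(xh)\,g(y)\,\tr(U_xKU_ya)\,\tr(bV_y^*ZV_x^*).
\end{gather*}
Put $\|g\|_*=\sup_yq^{|y|/2}|g(y)|$.

\begin{prop}\label{prop:entropy}
For almost every choice of the unitaries, for all choices of the data above and almost every $\xi$, we have in the limit
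\[
|\cD(g)-\cL(g)|\le C\big(|w|+\|g\|_*\big),
\]
where $C$ does not depend on $g$.
\end{prop}

In the proof, $C$ and $O(\cdot)$ may depend on $k,\gamma,\tau,\zeta,\omega,u,u'$. Dependence on $g$ is shown by a subscript.

\subsubsection*{The flow}
Regard $V$ and $Y$ as fixed. Let $U^\varepsilon$ be the flow at time $\varepsilon$ of $\dot U_s=A(U,Y)U_s$, with the other $k-1$ unitaries held fixed. Along it, $HY$ has derivative
\begin{equation}\label{eq:B}
B=AY_s-\pi(s^{-1})(AY)=\chi w\,T^*Y_s-Tw^*\chi Y_s-\pi(s^{-1})\big(\chi w\,T^*Y-Tw^*\chi Y\big).
\end{equation}

By a \emph{word} we mean a product of the matrices
\[
U_x,\quad V_x,\quad P,\quad Q,\quad PY,\quad\chi,\quad\chi Y',\quad Y'^*\chi Y''\qquad(Y',Y''\in\{Y,Y_s\})
\]
and their adjoints. Each of these is bounded in operator norm, uniformly in $N$, $U$ and $Y$. Both $A$ and $B$ are linear combinations of words, and $|B|\le C|w|$.

We record how words are differentiated. The derivative of a word with respect to $Y$ in the direction $X$ is a linear combination of terms $KXK'$ and $KX^*K'$, with $K,K'$ words. Now let $\partial_W$ be the derivative along $U_s\mapsto e^{tW}U_s$, for anti-Hermitian $W$. Then
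\[
\partial_WU_s=WU_s,\quad\partial_WU_s^*=-U_s^*W,\quad
\partial_W\chi=-\omega\,\chi WY_s(Y_s^*\chi)+\omega\,(\chi Y_s)Y_s^*W\chi .
\]
So $\partial_W$ of a word is a linear combination of terms $KWK'$, where $K$ and $K'$ are words apart from at most one extra factor $Y_s$ or $Y_s^*$ between them. Such a term in $\partial_WA$ contributes $\Tr K\Tr K'$ to the divergence $\dv A$ with respect to Haar measure. One more derivative along the flow leaves at most two extra factors. By Cauchy--Schwarz,
\begin{equation}\label{eq:second}
\Big|\frac{d}{d\varepsilon}B\Big|\le C_g(1+|Y|),\qquad
\Big|\frac{d}{d\varepsilon}\frac{\dv A}n\Big|\le C_g(1+|Y|)^2 .
\end{equation}

\subsubsection*{The first moment bound}
Given $V$, the pair $(U,\tau\sqrt\eta(H-z)^{-1}\xi)$ has density
\[
\mathfrak p(U,Y)=\mathrm{const}\cdot|\det(H-z)|^2\exp\Big(-\frac{n\,|(H-z)Y|^2}{\tau^2\eta}\Big)
\]
with respect to the product of Haar and Lebesgue measure. Define
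\[
\Lambda(U,Y)=\log\frac{\mathfrak p(U^\varepsilon,Y)}{\mathfrak p(U,Y)}+\int_0^\varepsilon\dv A(U^t,Y)\,dt .
\]
The integral is the logarithm of the Jacobian of $U\mapsto U^\varepsilon$, so $e^\Lambda$ has mean one under $\mathfrak p$. By Markov's inequality and Borel--Cantelli, almost surely
\begin{equation}\label{eq:markov}
\bE_\xi\exp\Lambda\big(U,\tau\sqrt\eta(H-z)^{-1}\xi\big)\le N^2\quad\text{for all large }N .
\end{equation}
We take $\varepsilon$ rational, so that there are only countably many choices of the parameters. Fix unitaries for which \eqref{eq:markov} holds for all of them and for which Lemma \ref{lem:strong} holds. This event does not refer to $E$ or $\Psi$.

Now let $Y$ be given by \eqref{eq:Y}. For large $N$ we have $\|(H-z)\Psi\|_2\le3\eta$. So the shift by $\sqrt M\Psi$ has relative entropy at most $9n\eta/\tau^2$ with respect to the centered Gaussian law. The variational formula for relative entropy and \eqref{eq:markov} give
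\begin{equation}\label{eq:DV}
\bE_\xi\Lambda(U,Y)\le9n\eta/\tau^2+2\log N .
\end{equation}

We expand the left side. The determinants contribute $o(n)$ as $N\to\infty$, because \eqref{eq:dos} is uniform in $U$. Put $\varrho=(H-z)Y=\tau\sqrt\eta\,\xi+\sqrt M(H-z)\Psi$. By \eqref{eq:second}, for $|\varepsilon|\le1$ the rest of $\Lambda/n$ is
\[
\varepsilon\frac{\dv A}n-\frac{2\varepsilon\Re\langle\varrho,B\rangle+\varepsilon^2|B|^2}{\tau^2\eta}
+O_g\Big((1+|Y|)^2\Big(\varepsilon^2+\frac{\varepsilon^2|\varrho|+|\varepsilon|^3}\eta\Big)\Big).
\]
Take $\varepsilon=\pm L\eta$ for a fixed rational $L>0$, and divide by $\eta$. The error term then has expectation $O_{g,L}(\sqrt\eta)$ for large $N$. Thus \eqref{eq:DV} becomes
\begin{equation}\label{eq:key}
L\,\Big|\bE_\xi\Big[\frac{\dv A}n-\frac{2\Re\langle\xi,B\rangle}{\tau\sqrt\eta}\Big]\Big|\le\tau^{-2}\,\bE_\xi(3+L|B|)^2+o(1),
\end{equation}
where $o(1)$ vanishes in the limit.

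For fixed $\eta$, the normalized trace of a word is a bounded function of $\xi$, Lipschitz with respect to $|\cdot|$. So it has variance $O(1/n)$, as does $|Y|$. For almost every $\xi$, all these quantities therefore differ from their means by $o(1)$ as $N\to\infty$. We fix such a $\xi$, which lets us drop expectations in the limit.

\subsubsection*{Identifying the two terms}
The divergence of $A$ is twice the real part of the contribution of $\chi wT^*$. The terms in which $\partial_W$ falls on $\pi(g)$ sum to exactly $n\cD(g)$. Those in which it falls on $\chi$ or $T^*$ are bounded in number and contain $w$, so they contribute $O(n(1+|Y|)|w|)$. Those in which it falls on the factor $U_u$ of $F$ form at most $|u|$ sums $\pm n\sum_xg(x)\tr(KU_x)\tr(K'V_x^*)$, with words $K,K'$ not depending on $x$ or $g$. We bound these by \eqref{eq:bessel}. In the limit,
\begin{equation}\label{eq:div}
n^{-1}\dv A=2\Re\cD(g)+O(|w|+\|g\|_*).
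\end{equation}

Let $\partial B$ be the complex linear part of the derivative of $B$ with respect to $Y$. Gaussian integration by parts gives
\[
(\tau\sqrt\eta)^{-1}\bE_\xi\langle\xi,B\rangle=n^{-1}\bE_\xi\Tr\big[\partial B\circ(H-z)^{-1}\big],
\]
where the trace is that of an operator on $N\times M$ matrices. In the limit, a term $X\mapsto KXK'$ of $\partial B$ contributes
\begin{equation}\label{eq:trace}
\sum_xG(x)\tr(U_xK)\tr(K'V_x^*).
\end{equation}
Indeed, the corresponding formula is exact for a polynomial in $H$. By \eqref{eq:bessel}, the sum is at most $C|K||K'|$ times the supremum of the kernel. So we may approximate the resolvent uniformly by polynomials and let $N\to\infty$. We may then let $\eta\to0$, since $G_z\to G$ pointwise and the decay \eqref{eq:Gbound} is uniform.

There are three kinds of terms in the derivative of \eqref{eq:B}.
\begin{itemize}
\item The derivative falls on neither $w$ nor $w^*$. There are boundedly many such terms, and each contributes $O(|w|)$.
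\item The derivative falls on $w$. Then the part $aXb$ of \eqref{eq:DF} is complex linear, and by \eqref{eq:trace} these terms sum to $\cL(g)$.
\item The derivative falls on $w^*$. Then the part $a'X^*b'$ becomes complex linear. Up to constants, we obtain the sums
\[
\sum_{x,y}G(xh)\,\overline{g(y)}\,\langle b',U_xTV_y\rangle\,\langle a',U_y^*\chi Y'V_x^*\rangle,\qquad(h,Y')\in\{(e,Y_s),(s,Y)\}.
\]
By \eqref{eq:twosided} and Cauchy--Schwarz on each product of spheres, each is at most
\[
C\|g\|_*\sum_{r,r'}(r+1)^2(r'+1)^2q^{-(r+r')/2}\le C\|g\|_* .
\]
\end{itemize}
Inserting this and \eqref{eq:div} in \eqref{eq:key} gives
\[
|\Re(\cD(g)-\cL(g))|\le C\big(L^{-1}+L|w|^2+|w|+\|g\|_*\big).
\]
Optimizing over $L$, and applying the result also to $\ri g$, proves Proposition \ref{prop:entropy}.\qed

\section{Small vector fields with nonzero divergence}\label{sec:field}
We now prove Proposition \ref{prop:stein}. Everything in this section is in the limit. We use
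\[
g_t=t\Re G_{E+\ri t}=\tfrac t2\big(G_{E+\ri t}+G_{E-\ri t}\big),\qquad0<t<1,
\]
and send first $t$ and then $\omega$ to zero. We write $o_\omega(1)$ for a quantity that tends to zero with $\omega$, uniformly in $t$. We write $o_t(1)$ for one that tends to zero with $t$ when $\omega$ is fixed.

\subsubsection*{Removing the cutoff}
Let $\cH$ be the Hilbert space ultraproduct of the spaces of $N\times M$ matrices with norm $|\cdot|$. The representation $\pi$ acts on $\cH$, and $\|\pi(g)\|\le\|\lambda(g)\|$ by Lemma \ref{lem:strong}. Hence $\pi(G_z)=(H-z)^{-1}$ for nonreal $z$. By \eqref{eq:Yfacts}, $HY=EY$.

Let $\cK\subset\cH$ be the closure of the families that are bounded in operator norm. It contains $F$ and $T$, and it is invariant under $\pi$ and under left multiplication by $\chi$. Let $Y^\flat$ be the projection of $Y$ onto $\cK$, and put $Y_s^\flat=\pi(s)Y^\flat$. Then $HY^\flat=EY^\flat$ and $T=\chi Y_s^\flat$.

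The limiting eigenvalue distribution of $YY^*+Y_sY_s^*$ has finite mean. As $\omega^{-1}(\omega x/(1+\omega x))^2\le x$, dominated convergence gives the first of the bounds
\begin{equation}\label{eq:cutoff}
\omega^{-1/2}|1-\chi|=o_\omega(1),\qquad\|T\|\le\omega^{-1/2}.
\end{equation}
The second is immediate from the definition of $\chi$. So $\chi\to1$ strongly on $\cK$, and $T\to Y_s^\flat$. In the same way $(1+\omega YY^*)^{-1}Y\to Y^\flat$, and pairing this with $Y$ gives $|Y^\flat|^2=\sigma_\tau^2$. It follows that
\begin{equation}\label{eq:traces}
\tr(T^*Y_s)=\sigma_\tau^2+o_\omega(1),\qquad\sum_{s\in S}\tr(T^*Y)=E\sigma_\tau^2+o_\omega(1).
\end{equation}
Here and below, we suppress the dependence of $\chi$, $T$, $\cD$ and $\cL$ on $s$.

\subsubsection*{The inequality becomes an equality}
By \eqref{eq:Gbound}, $|g_t(y)|\le Cte^{-ct|y|}q^{-|y|/2}$. The series $\cD(g_t)$ converges absolutely, by \eqref{eq:bessel} in $y$ and \eqref{eq:onesided} in $x$. For $\cM$, apply \eqref{eq:bessel} to both traces, in whichever of $x,y$ is longer. This gives
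\[
\sum_{|x|=r,\ |y|=r'}|\tr(U_xKU_ya)\tr(bV_y^*ZV_x^*)|\le Cq^{\min(r,r')}|K||Z|.
\]
Hence for $h\in\{e,s\}$ the series $\cM_{g_t}$ converges absolutely, and
\begin{equation}\label{eq:Mbound}
|\cM_{g_t}(K,Z,h)|\le C|K||Z|\sum_{r,r'}te^{-ctr'}q^{-|r-r'|/2}\le C|K||Z|,
\end{equation}
with $C$ independent of $t$ and $\omega$.

Approximate $g_t$ pointwise by finitely supported rational functions dominated by $|g_t|$. By dominated convergence and \eqref{eq:haagerup}, Proposition \ref{prop:entropy} extends to $g_t$. Now $\|g_t\|_*\le Ct$, and by the spectral theorem
\[
w=\frac{t(H-E)}{(H-E)^2+t^2}\,F\longrightarrow0\qquad(t\to0),
\]
since the multiplier is bounded and tends to zero at every real point, including $E$. Therefore
\begin{equation}\label{eq:equality}
\cD(g_t)-\cL(g_t)=o_t(1).
\end{equation}
It remains to compute the two sides.

\begin{lemma}\label{lem:D}
$\sum_{s}\cD(g_t)=\frac12\sqrt{4q-E^2}\,\langle Y,F\rangle+o_\omega(1)+o_t(1)$.
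\end{lemma}
\begin{proof}
Let $z=E\pm\ri t$ and $m=m(z)$, as in \eqref{eq:G}. Put $\Gamma=\pi(G_z)$, and let $\Gamma_s$ be the part of this sum over the words that begin with $s$. Then $\Gamma_s=m\pi(s)(\Gamma-\Gamma_{s^{-1}})$. Combining this with the same identity for $s^{-1}$ gives
\[
\Gamma_s=\frac{m\pi(s)-m^2}{1-m^2}\,\Gamma .
\]
In particular, $\|\Gamma\|,\|\Gamma_s\|\le C/t$. Summing over $x$ in the definition of $\cD$,
\[
\cD(G_z)=\sum_ym^{|y|}\tr(\chi U_y)\,\langle T,X_yV_y^*\rangle,
\]
where $X_y=(\Gamma_s-\Gamma)F$ if $y$ ends with $s^{-1}$, and $X_y=\Gamma_sF$ otherwise. For $y\ne e$ we may replace $\chi$ by $\chi-1$ in the trace. By \eqref{eq:bessel} for $U$ and for $V$, these terms sum to $O(|1-\chi|\,\|T\|/t)$. Thus \eqref{eq:cutoff} gives
\[
t\,\cD(G_z)=t\langle Y_s^\flat,\Gamma_sF\rangle+o_\omega(1).
\]
Since $HY^\flat=EY^\flat$ and $F\in\cK$,
\[
\sum_st\langle Y_s^\flat,\Gamma_sF\rangle=\frac{dm-Em^2}{1-m^2}\cdot\frac t{E-z}\,\langle Y,F\rangle .
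\]
Here $t/(E-z)=\pm\ri$. As $E=qm+1/m$ in the limit $t\to0$, the first fraction tends to $qm(E\pm\ri0)$. The average over the two signs is $-q\Im m(E+\ri0)=\frac12\sqrt{4q-E^2}$.
\end{proof}

\begin{lemma}\label{lem:L}
$\sum_{s}\cL(g_t)=\frac12\sqrt{4q-E^2}\,\sigma_\tau^2\sum_v\varphi(v)\alpha(vu)\beta(vu')+o_\omega(1)+o_t(1)$.
\end{lemma}
\begin{proof}
Let $Z$ be $T^*Y_s$ or $T^*Y$, so that $|Z|\le C\omega^{-1/2}$. By \eqref{eq:cutoff} and \eqref{eq:Mbound}, replacing $\chi$ by $1$ in $\cM_{g_t}(\chi,Z,h)$ costs $o_\omega(1)$. With $v=xy$,
\[
\cM_{g_t}(1,Z,h)=\sum_v\alpha(vu)\sum_yG(vy^{-1}h)\,g_t(y)\,\tr(V_v^*b\,V_y^*ZV_y).
\]
The proof of \eqref{eq:Mbound} bounds the part with $|v|>\ell$ by $C|Z|(\sum_{|v|>\ell}|\alpha(vu)|^2)^{1/2}$, uniformly in $t$. Since $\alpha\in\ell^2$, we may take the limit $t\to0$ separately for each $v$.

For fixed $v$, we have $|G(vy^{-1}h)g_t(y)|\le C_vtq^{-|y|}$. By \eqref{eq:onesided} for conjugation by $V$, the traceless part of $Z$ contributes at most $C_vt|Z|\sum_r(r+1)q^{-r/2}=o_t(1)$. So the last trace may be replaced by $\beta(vu')\tr Z$.

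Now let $y$ be a uniformly random word of length $r>|v|+1$. Then
\[
|vy^{-1}h|-r=(|vy^{-1}|-r)+(|y^{-1}h|-r).
\]
The first bracket depends on the last $|v|$ letters of $y$, and the second on its first letter. These become independent as $r\to\infty$, because $k\ge2$. By \eqref{eq:G} and the definition of $\varphi$, the mean of $G(vy^{-1}h)/G(y)$ therefore tends to $\varphi(v)\varphi(h)$. Moreover, $\sum_y|G(y)g_t(y)|$ is bounded, and each fixed sphere contributes $O(t)$ to it. Hence
\[
\lim_{t\to0}\sum_yG(vy^{-1}h)g_t(y)=\varphi(v)\varphi(h)\lim_{t\to0}\sum_yG(y)g_t(y)=\varphi(v)\varphi(h)\Im G(e),
\]
where the last step uses \eqref{eq:resid}. We have shown that
\[
\cM_{g_t}(1,Z,h)=\Im G(e)\,\varphi(h)\tr Z\sum_v\varphi(v)\alpha(vu)\beta(vu')+o_t(1).
\]
Finally, $\varphi(e)=1$ and $\varphi(s)=E/d$. By \eqref{eq:traces} and \eqref{eq:KM}, the sum over $s$ produces the factor $\Im G(e)\,(d-E^2/d)\,\sigma_\tau^2=\frac12\sqrt{4q-E^2}\,\sigma_\tau^2$.
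\end{proof}

Since $E^2<4q$, Proposition \ref{prop:stein} follows from \eqref{eq:equality} and Lemmas \ref{lem:D} and \ref{lem:L}.\qed

\section{Excluding mass at low rank}\label{sec:deloc}
We prove Theorem \ref{thm:deloc}. In this section $C$ is an absolute constant, $C_\gamma$ depends only on $\gamma$, and $C'$ and $\kappa_0$ may depend on $k,\gamma,I$. We write $(X,X')=\Tr X^*X'$.

Call $V$ \emph{expanding} if $\|\sum_sV_sKV_s^*\|_2\le3\sqrt q\,\|K\|_2$ for all traceless $K$, and similarly for $U$. By Lemma \ref{lem:strong}, almost surely both are expanding for large $N$ (see also \cite{Hastings}). For positive semidefinite $K,K'$, expansion gives
\begin{equation}\label{eq:expand}
\sum_s\Tr(K'V_sKV_s^*)\le3\sqrt q\,\|K\|_2\|K'\|_2+\frac dM\Tr K\Tr K' .
\end{equation}

\subsubsection*{The test vector}
For $z=E'+\ri\kappa$ with $E'\in I$ and $0<\kappa\le\kappa_0$, put
\[
f_z(x)=\Re\frac1{x-z}-c_z\Im\frac1{x-z},\qquad c_z=\frac{\Re G_z(e)}{\Im G_z(e)} .
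\]
Then $|c_z|\le C'$, and so for real $x$,
\begin{equation}\label{eq:inverse}
|f_z(x)|\le\frac{C'}{|x-z|},\qquad|1-(x-E')f_z(x)|\le\frac{C'\kappa}{|x-z|}.
\end{equation}
Thus $f_z(H)$ is an approximate inverse of $H-E'$. The point of the coefficient $c_z$ is that $\hat f_z(e)=0$. By \eqref{eq:Gbound} and \eqref{eq:phi}, $|\hat f_z(x)|\le2(|x|+2)q^{-(|x|+1)/2}$ for all $x$. Summing over $x\ne e$ gives
\begin{equation}\label{eq:l4}
\|\hat f_z\|_{\ell^4}\le Ck^{-3/4}.
\end{equation}

\begin{lemma}\label{lem:good}
Suppose that $\kappa_0$ is small enough, $N$ is large, and $1\le R\le\kappa^{100}N$. Let $\Phi$ be a deterministic $N\times M$ partial isometry of rank $R$. Let $\cG(\Phi,z)$ be the set of $(U,V)$ for which $V$ is expanding and
\[
\|f_z(H)\Phi\|_4\le Ck^{-3/4}R^{1/4},\qquad\|(H-z)^{-1}\Phi\|_2\le C\sqrt{R/\kappa}.
\]
For a suitable absolute constant $C$, we have $\bP(\cG(\Phi,z))\ge1/2$.
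\end{lemma}
\begin{proof}
Suppose first that $R=1$. On $[-d,d]$, the functions $f_z$ and $(x-z)^{-1}$ are within $C'\kappa^{-2}e^{-1/(C'\kappa)}\le1/k$ of polynomials of degree $\lceil\kappa^{-2}\rceil$, by their Chebyshev expansions. As $\kappa\ge N^{-1/100}$, the error in Lemma \ref{lem:poly} is at most $C'\kappa^{-20}/M=o(1)$. So \eqref{eq:l4} and \eqref{eq:resid} give
\[
\bE\|f_z(H)\Phi\|_4^4\le Ck^{-3},\qquad\bE\|(H-z)^{-1}\Phi\|_2^2\le C/\kappa .
\]

For general $R$, unitary invariance lets us take $\Phi=\sum_{j\le R}a_jb_j^*$, where $(a_j)$ and $(b_j)$ are independent uniformly random orthonormal families. The summands have independent uniform phases. So the second expectation is multiplied by $R$, and with $X_j=f_z(H)(a_jb_j^*)$,
\[
\bE\Big\|\sum_jX_j\Big\|_4^4=R\,\bE\|X_1\|_4^4+R(R-1)\,\bE\Tr\big(X_1X_1^*X_2X_2^*+X_1^*X_1X_2^*X_2\big).
\]
Given $H,a_1,b_1$, the covariance of $a_2b_2^*$ is at most $4/n$ times the identity. Hence the conditional means of $X_2X_2^*$ and $X_2^*X_2$ have norm at most $4\|f_z\|_\infty^2/M$. The last term is therefore at most $8R^2\|f_z\|_\infty^4/M\le C'\kappa^{96}R\le k^{-3}R$. Markov's inequality finishes the proof.
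\end{proof}

\subsubsection*{The union bound}
For each $R$, choose $\frac18$-nets in operator norm of the $N\times R$ and the $M\times R$ isometries. Taking products gives a set $\mathcal N_R$ of partial isometries of rank $R$ which is $\frac14$-dense among them. By the volume bound, we may take $|\mathcal N_R|\le24^{4NR}\le e^{13NR}$. Let $\kappa$ range over the powers of $2$ in $[N^{-1/100},\kappa_0]$, and $E'$ over a minimal $\kappa$-net of $I$. This gives at most $N$ values of $z$.

By Lemmas \ref{lem:good} and \ref{lem:conc} and Borel--Cantelli, the following holds almost surely for large $N$. For all these $z$, all $R\le\kappa^{100}N$ and all $\Phi\in\mathcal N_R$, there is $(U^0,V^0)\in\cG(\Phi,z)$ with
\begin{equation}\label{eq:close}
\sum_{s\in S}\big(\|U_s-U_s^0\|_2^2+\|V_s-V_s^0\|_2^2\big)\le C_\gamma R .
\end{equation}
It is essential that the constant here does not depend on $k$. The rest of the argument is deterministic.

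\subsubsection*{The worst scale}
Let $\Psi$ be a unit vector, let $E\in I$, and put $\theta=\|(H-E)\Psi\|_2$. Let $R$ be an index $j$ that maximizes $jp_j(j/N+\theta)^{-1/100}$, and put $J=Rp_R$. Let $\kappa$ be the smallest power of $2$ with $\kappa^{100}\ge R/N+\theta$. It suffices to show that $J\le C'\kappa$. Since $J\le1$, we may assume $\kappa\le\kappa_0$. By maximality,
\[
p_j\le\frac Jj\max(1,j/R)^{1/100}\qquad\text{for all }j .
\]
Write $\Psi=\Psi_1+\Psi_2$, where $\Psi_1$ consists of the first $\lfloor k^{-3/2}R\rfloor$ terms of the singular value decomposition. Summing the last bound gives
\begin{equation}\label{eq:split}
\|\Psi_1\|_{4/3}\le Ck^{-3/8}R^{1/4}\sqrt J,\qquad\|\Psi_2\|_4\le Ck^{3/8}R^{-1/4}\sqrt J .
\end{equation}

Choose $\Phi\in\mathcal N_R$ within $\frac14$ of the partial isometry formed from the first $R$ pairs of singular vectors of $\Psi$. The difference has rank at most $2R$, so
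\begin{equation}\label{eq:lower}
|(\Phi,\Psi)|\ge\sum_{j\le R}\sqrt{p_j}-\frac14\sum_{j\le2R}\sqrt{p_j}\ge\frac12\sqrt{RJ}.
\end{equation}
Choose $E'$ in the net with $|E'-E|\le\kappa$, and $(U^0,V^0)$ as in \eqref{eq:close}. Let $H^0$ be the corresponding Hamiltonian, and put $X=f_z(H^0)\Phi$. By \eqref{eq:inverse} and the definition of $\cG(\Phi,z)$,
\[
\|X\|_4\le Ck^{-3/4}R^{1/4},\qquad\|X\|_2\le C'\sqrt{R/\kappa},\qquad\|\Phi-(H^0-E')X\|_2\le C'\sqrt{\kappa R}.
\]
Since $\|(H-E')\Psi\|_2\le2\kappa$, it follows that
\begin{equation}\label{eq:upper}
|(\Phi,\Psi)|\le|((H-H^0)X,\Psi)|+C'\sqrt{\kappa R}.
\end{equation}

For $\Psi_1$, H\"older's inequality and \eqref{eq:split} give
\[
|((H-H^0)X,\Psi_1)|\le2d\,\|X\|_4\|\Psi_1\|_{4/3}\le Ck^{-1/8}\sqrt{RJ}.
\]
For $\Psi_2$, we write
\[
(H-H^0)X=\sum_s\big[(U_s-U_s^0)X(V_s^0)^*+U_sX(V_s-V_s^0)^*\big].
\]
Apply Cauchy--Schwarz with \eqref{eq:close}, and then \eqref{eq:expand} for $V^0$ and for $U$. This gives
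\begin{align*}
|((H-H^0)X,\Psi_2)|^2&\le C_\gamma R\sum_s\big(\|\Psi_2V_s^0X^*\|_2^2+\|X^*U_s^*\Psi_2\|_2^2\big)\\
&\le C_\gamma R\Big(\sqrt k\,\|X\|_4^2\|\Psi_2\|_4^2+\frac dM\|X\|_2^2\Big)\le C_\gamma k^{-1/4}RJ+C'\kappa R,
\end{align*}
where we used $R/N\le\kappa^{100}$. Combining these bounds with \eqref{eq:lower} and \eqref{eq:upper},
\[
\tfrac12\sqrt J\le C_\gamma k^{-1/8}\sqrt J+C'\sqrt\kappa .
\]
If $k\ge k_0(\gamma)$, then $J\le C'\kappa$. This proves Theorem \ref{thm:deloc}.\qed

\appendix
\section{From Haar unitaries to the free group}\label{app:free}
\subsection{Strong convergence and concentration}
Haagerup's inequality \cite{Haagerup} states that if $g$ is supported on words of length $r$, then
\begin{equation}\label{eq:haagerup}
\|\lambda(g)\|\le(r+1)\|g\|_{\ell^2}.
\end{equation}

\begin{lemma}\label{lem:strong}
Almost surely, the following hold.
\begin{enumerate}
\item For all $x\ne e$, $\tr U_x\to0$ and $\tr V_x\to0$.
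\item For all finitely supported $g$, $\limsup\|\pi(g)\|\le\|\lambda(g)\|$. The same holds if $\pi$ is replaced by conjugation by $U$, or by $V$, on traceless matrices.
\item For all $c$ supported on $\{|x|=r,\ |y|=r'\}$,
\[
\limsup\Big\|\sum_{x,y}c(x,y)\,U_x\otimes\overline{V_y}\Big\|\le(r+1)(r'+1)\|c\|_{\ell^2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 is asymptotic freeness \cite{Voiculescu}, and the statement on conjugation is a case of the main result of \cite{BC1}. Convergence in probability of these Lipschitz quantities implies almost sure convergence, by concentration.

For the rest we use \cite[Theorem 1.5]{CGV}. It implies that, for a fixed finite set of words and matrices $K_x$ of dimension at most $N$ that are independent of $U$,
\[
\Big\|\sum_xU_x\otimes K_x\Big\|\le(1+o(1))\Big\|\sum_x\lambda(x)\otimes K_x\Big\|\quad\text{almost surely}.
\]
The claim for $\pi$ follows, since $\lambda\otimes\overline V$ is a multiple of $\lambda$. For part 3, take $K_x=\sum_yc(x,y)\overline{V_y}$. The norm on the right is at most $\|\sum_x\|K_x\|\lambda(x)\|$. Now apply \eqref{eq:haagerup}, and bound each $\|K_x\|$ by the same two results for $\overline V$. It suffices to treat countably many $g$ and $c$.
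\end{proof}

Since $n^{-1}\Tr\pi(x)=\tr U_x\tr V_x^*$, part 1 for $V$ alone shows that for continuous $f$,
\begin{equation}\label{eq:dos}
n^{-1}\Tr f(H)\to\hat f(e),\quad\text{uniformly over all }U_1,\dots,U_k\in\mathrm U(N).
\end{equation}
By Bessel's inequality and duality, the lemma also gives the following bounds in the limit:
\begin{gather}
\sum_x|\tr(KU_x)|^2\le\tr K^*K,\qquad\sum_x|\tr(K'V_x)|^2\le\tr K'^*K',\label{eq:bessel}\\
\sum_{|x|=r}|\langle X,\pi'(x)X'\rangle|^2\le(r+1)^2|X|^2|X'|^2,\label{eq:onesided}\\
\sum_{|x|=r,\ |y|=r'}|\langle X,U_xX'V_y^*\rangle|^2\le(r+1)^2(r'+1)^2|X|^2|X'|^2.\label{eq:twosided}
\end{gather}
In \eqref{eq:onesided}, either $\pi'=\pi$, or $\pi'$ is conjugation by $V$ and $X'$ is traceless.

\begin{lemma}[\cite{MM}]\label{lem:conc}
Give $\mathrm U(N)^k\times\mathrm U(M)^k$ the $\ell^2$ sum of the Hilbert--Schmidt metrics. There are absolute constants $c,C>0$ such that, if $\bP(\cG)\ge1/2$, then $\bP(\operatorname{dist}((U,V),\cG)\ge t)\le Ce^{-cMt^2}$ for all $t>0$.
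\end{lemma}

\subsection{Polynomials of growing degree}
The following is an application of the polynomial method of \cite{CGTV,MdlS,CGV}.

\begin{lemma}\label{lem:poly}
Let $f$ be a polynomial of degree at most $L\ge1$, let $\Phi$ be a deterministic partial isometry of rank one, and let $p\in\{2,4\}$. Then, with the supremum taken over $[-d,d]$,
\[
\Big|\bE\|f(H)\Phi\|_p^p-\|\hat f\|_{\ell^p}^p\Big|\le CL^8\|f\|_\infty^p/M .
\]
\end{lemma}
\begin{proof}
We may assume $\|f\|_\infty=1$ and $\Phi=e_1e_1^*$. Call the expectation $\psi(N,M)$. It lies in $[0,1]$ for all positive integers $N,M$. For $p=4$ it equals
\[
\sum_{x_1,\dots,x_4}\overline{\hat f(x_1)}\hat f(x_2)\overline{\hat f(x_3)}\hat f(x_4)\;
\bE\big[(U_{x_1^{-1}x_2})_{11}(U_{x_3^{-1}x_4})_{11}\big]\;\bE\big[(V_{x_2^{-1}x_3})_{11}(V_{x_4^{-1}x_1})_{11}\big],
\]
and there is a similar formula for $p=2$. Since $(U_x)_{11}\to\mathbf 1_{x=e}$ in probability, $\psi(\infty,\infty)=\|\hat f\|_{\ell^p}^p$.

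Fix $M$, and put $\ell=4L$ and $D=2\ell^2$. By the Weingarten formula \cite{CS}, for $N\ge\ell$ the function $\psi(N,M)$ is rational in $N$, with denominator dividing $\prod_{|j|<\ell}(N+j)^\ell$. As it is bounded, it equals $h(1/N)/h_0(1/N)$, where $h_0(t)=\prod_{0<j<\ell}(1-j^2t^2)^\ell$ and $h$ is a polynomial of degree at most $D$.

Let $N_0=4D^2$, and work on the interval $[0,1/N_0]$. There $1-\ell^4t^2\le h_0(t)\le1$. So $|h|\le1$ at the points $1/N$, and these are $N_0^{-2}$-dense. The Markov brothers' inequality gives $\|h'\|_\infty\le2D^2N_0\|h\|_\infty$. Hence $\|h\|_\infty\le1+\frac12\|h\|_\infty$, and then $\|h'\|_\infty\le16D^4$. It follows that $|\psi(N,M)-\psi(\infty,M)|\le CL^8/N$ for $N\ge N_0$. For $N<N_0$ this bound is trivial. Repeating the argument for $M\mapsto\psi(\infty,M)$ finishes the proof.
\end{proof}

\section{The Green's function of the free group}\label{app:green}
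The facts below are classical; see \cite{FP}. For nonreal $z$, let $m=m(z)$ be the root of $qm+1/m=z$ with $|m|<q^{-1/2}$. Then
\begin{equation}\label{eq:G}
G_z(x)=\frac m{m^2-1}\,m^{|x|}.
\end{equation}
For $0<|\Im z|\le1$, and a constant $c>0$ depending on $k$, this gives
\begin{equation}\label{eq:Gbound}
|G_z(x)|\le2\,q^{-(|x|+1)/2}e^{-c|\Im z||x|}.
\end{equation}
For $E$ in the bulk, $m$ and $G_z(x)$ extend continuously from the upper half plane, with
\begin{equation}\label{eq:KM}
m(E+\ri0)=\frac{E-\ri\sqrt{4q-E^2}}{2q},\qquad\Im G_{E+\ri0}(e)=\frac{d\sqrt{4q-E^2}}{2(d^2-E^2)}.
\end{equation}
The resolvent identity reads
\begin{equation}\label{eq:resid}
\sum_yG_z(y)G_{z'}(y)=\frac{G_z(e)-G_{z'}(e)}{z-z'},\qquad\text{so that}\qquad\|G_z\|_{\ell^2}^2=\frac{\Im G_z(e)}{\Im z}.
\end{equation}
By \eqref{eq:Gbound}, the first identity remains true for $z=E+\ri0$ and nonreal $z'$.

For $|E|\le2\sqrt q$, the \emph{spherical function} $\varphi_E(x)$ is the average of $m(E+\ri0)^{|xy|-|y|}$ over the words $y$ of any fixed length $r\ge|x|$. It is real and depends only on $|x|$, and $\varphi_E(s)=E/d$ for $s\in S$. If $\rho$ is the Kesten--McKay law, then $\hat f(x)=\int f(E)\varphi_E(x)\,d\rho(E)$. Exactly $j$ letters of $x$ cancel in $xy$ with probability at most $q^{-j}$. Therefore, for $\Im z>0$,
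\begin{equation}\label{eq:phi}
|\varphi_E(x)|\le(|x|+1)q^{-|x|/2},\qquad|\Im G_z(x)|\le(|x|+1)q^{-|x|/2}\Im G_z(e).
\end{equation}

\end{document}
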